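\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ssupp}{\operatorname{sing\,supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\renewcommand{\proofname}{{\sc Proof}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\title[Augmented operators and the minimum principle]{Surjectivity of an augmented partial differential operator is equivalent to a minimum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every constant coefficient operator $P(D)$ and every open set $X\subseteq\R^d$ we characterize the surjectivity of the augmented operator $P^+(D)$ on $\mathscr{D}'(X\times\R)$ by a minimum principle for the boundary distance of $X$. The main step is to show that H\"ormander's necessary condition for $P$-convexity for singular supports is always sufficient. As a consequence, a surjective operator of order $m$ whose augmented operator is not surjective exists if and only if $d\geq3$ and $m\geq3$, and a hypoelliptic one exists if and only if $d\geq3$ and $m\geq4$.
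\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a non-constant complex polynomial on $\R^d$, let $D=-i\partial$, and let $X\subseteq\R^d$ be open. Regarding $P$ as a polynomial in $d+1$ variables which does not depend on the last one, we obtain the augmented operator $P^+(D)$ on $\mathscr{D}'(X\times\R)$. We call $(P,X)$ a {\it counterexample} if $P(D)$ is surjective on $\mathscr{D}'(X)$ and $P^+(D)$ is not surjective on $\mathscr{D}'(X\times\R)$.

Whether counterexamples exist is \cite[Problem 9.1]{BD} of Bonet and Doma\'nski, which arose in their study of solutions depending on a parameter. They showed that, when $P(D)$ is surjective on $\mathscr{D}'(X)$, surjectivity of $P^+(D)$ amounts to the invariant $(P\Omega)$ for its kernel. Under the same hypothesis this is equivalent to $(\Omega)$ for the kernel in $C^\infty(X)$, as Debrouwere and Kalmes proved in \cite{DK1}. In \cite{DK2} they expressed both invariants by shifted fundamental solutions and asked for concrete conditions on $P$ and $X$.

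Kalmes \cite{K3} found a hypoelliptic counterexample of order eight in each dimension $d\geq3$. There is no counterexample if $X$ is convex \cite{BD}, if $P$ is elliptic (Vogt \cite{Vogt}), if $d=2$ \cite{K2}, or if $P$ is elliptic along a subspace or a product of first order factors \cite{K4}. Recently Cia\'s and Kalmes \cite{CK} added all semi-elliptic operators to this list.

The central difficulty is $P$-convexity for singular supports. H\"ormander \cite{H72}, \cite[Corollary 11.3.2]{H} associated with $P$ a function $\sigma_P$ of subspaces $V\subseteq\R^d$, recalled below, and proved that this convexity forces the boundary distance $d_X$ to satisfy the minimum principle along $V^\perp$ whenever $\sigma_P(V)=0$. The converse is known for real principal type \cite[Section 10.8]{H}, in the plane \cite{K1}, for complements of convex cones \cite{K2}, and when the zeros of $\sigma_P$ form a subspace on which $\sigma_P$ vanishes \cite{K4}.

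We prove this converse for all $P$ and $X$ (Theorem \ref{convex}). From it we obtain our main result, Theorem \ref{main}. In terms of H\"ormander's second function $\sigma_P^0$, it says that {\it $P^+(D)$ is surjective on $\mathscr{D}'(X\times\R)$ if and only if $d_X$ satisfies the minimum principle along $V^\perp$ for every subspace $V$ with $\sigma_P^0(V)=0$.} No hypothesis on $P$ or $X$ is needed, and the same condition characterizes $(P\Omega)$ and $(\Omega)$ for the kernels of surjective operators. It follows that there are no counterexamples among the operators of order two, nor among the homogeneous ones, the hyperbolic ones, or those of principal type. Finally, Theorem \ref{range} determines all dimensions and orders in which counterexamples occur. The least order is three, and for hypoelliptic operators it is four.

The proof of Theorem \ref{convex} borrows three tools. These are the Gaussian (FBI) transform, the argument with subharmonic functions behind Kashiwara's watermelon theorem (for both see Sj\"ostrand \cite{Sj}), and Bony's description of invariant sets by exterior normals \cite{Bony}. We prove the versions we need. They are applied to a limit of translates and dilates of $P$ which carries a singularity and depends on as few variables as possible.

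\section{Notation and auxiliary results}

Throughout, $P$ has degree $m\geq1$ and $P_k$ is its homogeneous part of degree $k$. A subspace of $\R^d$ is {\it characteristic} if $P_m$ vanishes on it. For a polynomial $Q\neq0$ and a subspace $V\subseteq\R^d$ put
\[\|Q\|_V:=\sup\{|Q(\eta)|;\,\eta\in V,|\eta|\leq1\},\qquad\|Q\|:=\|Q\|_{\R^d},\qquad[Q]:=Q/\|Q\|.\]
For $\xi\in\R^d$ and $t>0$ let $\tilde P(\xi,t):=\|P(\xi+t\,\cdot)\|$ and $P_{\xi,t}:=[P(\xi+t\,\cdot)]$. The two functions of H\"ormander \cite{H72} are
\[\sigma_P(V):=\inf_{t>1}\liminf_{\xi\to\infty}\|P_{\xi,t}\|_V,\qquad\sigma_P^0(V):=\inf_{t>1,\,\xi\in\R^d}\|P_{\xi,t}\|_V.\]
Thus $\sigma_P^0\leq\sigma_P$, both equal $1$ at $\R^d$, and both are unchanged if $P(\xi)$ is replaced by $P(-\xi)$. A {\it localization at infinity} of $P$ is a non-zero multiple of a limit of $P_{\xi_j,1}$ with $\xi_j\to\infty$. The polynomial $P$ is hypoelliptic if and only if all these are constant, and also if and only if $|\im\zeta|\to\infty$ as $\zeta\to\infty$ in the complex zero set of $P$ \cite[Section 11.1]{H}.

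Let $d_X(x):=\dist(x,\R^d\setminus X)$ for $x\in\R^d$. We say that $d_X$ satisfies the {\it minimum principle along} a subspace $W\neq\{0\}$ if $\min_Kd_X=\min_{\partial K}d_X$ for every $x$ and every non-empty compact $K\subseteq X\cap(x+W)$, where the boundary is taken in $x+W$. For $X=\R^d$ the condition is void.

The set $X$ is {\it $P$-convex for supports} if for every compact $K\subseteq X$ there is a compact $L\subseteq X$ such that $u\in\mathscr{E}'(X)$ and $\supp P(-D)u\subseteq K$ imply $\supp u\subseteq L$. Replacing $\supp$ by $\ssupp$ defines {\it $P$-convexity for singular supports}. We use the following results from \cite{H}.
\begin{itemize}
\item[(H1)] $P(D)$ is surjective on $C^\infty(X)$ if and only if $X$ is $P$-convex for supports. It is surjective on $\mathscr{D}'(X)$ if and only if, in addition, $X$ is $P$-convex for singular supports (Sections 10.6, 10.7).
\item[(H2)] For $u\in\mathscr{E}'(\R^d)$ the supports of $u$ and $P(D)u$ have the same convex hull, and so do their singular supports (Section 7.3). We write $\ch$ for the convex hull.
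\item[(H3)] If $X$ is $P$-convex for supports, then $\supp u$ and $\supp P(-D)u$ have the same distance from $\R^d\setminus X$ for all $u\in\mathscr{E}'(X)$, and $d_X$ satisfies the minimum principle along $V^\perp$ for every characteristic line $V$ (Theorems 10.6.3, 10.8.1).
\item[(H4)] If $X$ is $P$-convex for singular supports and $\sigma_P(V)=0$, then $d_X$ satisfies the minimum principle along $V^\perp$ (Corollary 11.3.2).
\end{itemize}

\begin{lem}\label{minimum}
The minimum principle always holds along $\R^d$. If it holds along $W$, then it holds along every larger subspace. It holds along $\R w$ if every line parallel to $w$ meets $X$ in a convex set.
\end{lem}

\begin{proof}
For the first assertion, join a point of $K$ to a nearest point of $\R^d\setminus X$; this segment meets $\partial K$. For the second, intersect $K$ with the translate of $W$ through a point where $d_X|_K$ is minimal. For the third, note that if $X$ contains the open balls of radius $\delta$ about $x$ and $x+w$, then it contains those about all points in between.
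\end{proof}

\begin{lem}\label{sigma}
Let $V\subseteq\R^d$ be a subspace.
\begin{itemize}
\item[i)] $\sigma_P$ is increasing in $V$ and continuous on each Grassmannian. Moreover, $\sigma_P^0(V)\leq\sigma_{P_m}^0(V)$.
\item[ii)] If the principal part of a localization at infinity of $P$ vanishes on $V$, then $\sigma_P(V)=0$.
\item[iii)] If $V\neq\{0\}$ and $\|P_{\xi_j,t_j}\|_V\to0$ with $t_j\geq1$ bounded, then we have $\liminf_{\xi\to\infty}\|P_{\xi,t}\|_V=0$ for all $t>0$, so that $\sigma_P(V)=0$.
\item[iv)] If $\|P_{\xi_j,t_j}\|_V\to0$, $t_j\to\infty$ and $\log|\xi_j|/\log t_j\to\infty$, then $\sigma_P(V)=0$.
\end{itemize}
\end{lem}

\begin{proof}
i) The polynomials $P_{\xi,t}$ are uniformly Lipschitz on the unit ball, which gives the continuity. The inequality, which is \cite[Lemma 6.1]{H72}, follows from $P_{\lambda\xi,\lambda t}\to(P_m)_{\xi,t}$ as $\lambda\to\infty$.

ii) If $P_{\xi_j,1}\to Q$ with $\xi_j\to\infty$, then $\sigma_P(V)\leq\|Q_{0,t}\|_V$ for $t>1$. Let $t\to\infty$.

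iii) By equivalence of norms, $\|P_{\xi_j,t}\|_V\to0$ for each fixed $t$. This suffices if $(\xi_j)$ is unbounded. Otherwise $P$ vanishes on the unbounded set $\xi+V$, where $\xi$ is a limit point of $(\xi_j)$.

iv) Suppose that $\sigma_P(V)>c>0$. The supremum of $0$ and all $|\xi|$ with $\|P_{\xi,t}\|_V\leq c$ is then finite for every $t>1$. By the Tarski--Seidenberg theorem it is a semi-algebraic function of $t$, hence at most $t^k$ for some $k$ and all large $t$ \cite[Appendix A.2]{H}. Thus $|\xi_j|\leq t_j^k$ for large $j$, a contradiction.
\end{proof}

For $v\in C_c(\R^d)$ and $t\geq0$ define
\[T_tv(x,\xi):=\int v(y)e^{-t|y-x|^2/2-i\langle y,\xi\rangle}\,dy.\]
Then $|T_tv|\leq\|v\|_{L^1}$ and $T_0v(x,\xi)=\hat v(\xi)$. Let $\gamma_a$ be the Gaussian probability measure on $\R^d$ with mean $0$ and covariance $aI$. Markov's inequality gives
\begin{equation}\label{tail}
\gamma_a(\{|y|\geq\rho\})\leq(1-\kappa)^{-d/2}e^{-\kappa\rho^2/(2a)}\qquad(0<\kappa<1).
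\end{equation}
The formulas for the Fourier transform of a Gaussian and for the convolution of two Gaussians yield
\begin{align}
|T_tv(x,\xi)|&\leq\int|T_sv(x,\xi+\theta)|\,d\gamma_{t-s}(\theta)&&(0\leq s<t),\label{up}\\
T_sv(x,\xi)&=(t/s)^{d/2}\int T_tv(x+y,\xi)\,d\gamma_{1/s-1/t}(y)&&(0<s<t).\label{down}
\end{align}
With $z^2:=\sum z_k^2$, the entire function $F_{\xi,t}v(z):=\int v(y)e^{-t(z-y)^2/2-i\langle y,\xi\rangle}dy$ on $\C^d$ satisfies
\begin{equation}\label{entire}
|F_{\xi,t}v(x-i\eta)|=e^{t|\eta|^2/2}\,|T_tv(x,\xi+t\eta)|\qquad(x,\eta\in\R^d).
\end{equation}

\begin{lem}\label{hopf}
Let $h$ be subharmonic in $\C$ with $h(0)\geq0$ and $h(\zeta)\leq(\re\zeta)^2/2$. If $h\leq0$ in the strip $0<\re\zeta<r$, then $h=0$ there.
\end{lem}

\begin{proof}
Otherwise $h<0$ throughout the strip. With $\rho=r/2$, the maximum principle gives $h(\zeta)\leq-c\log(\rho/|\zeta-\rho|)$ for $\rho/2<|\zeta-\rho|<\rho$ and some $c>0$. Hence $h(\zeta)\leq-c'|\zeta|$ for small $\zeta\neq0$ with $|\arg\zeta|\leq\pi/4$, where $c'>0$. The mean of $h$ over a small circle $|\zeta|=\varepsilon$ is then at most $\varepsilon^2/2-c'\varepsilon/4<0$. This contradicts $h(0)\geq0$.
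\end{proof}

\section{Convexity for singular supports}

\begin{theo}\label{propagation}
Let $u\in\mathscr{E}'(\R^d)$ and let $Y\subseteq\R^d$ be open. Suppose that $P(D)u$ is smooth in $Y$ and $u$ is not. Then there are $x\in Y$ and a subspace $V$ with $\sigma_P(V)=0$ such that $\ssupp u$ contains the component of $x$ in $Y\cap(x+V^\perp)$.
\end{theo}

\begin{proof}
Convolution with a compactly supported parametrix of a high power of the Laplacian changes neither $\ssupp u$ nor $\ssupp P(D)u$. So we may assume that $u\in C_c^m(\R^d)$ and $\|u\|_{L^1}\leq1$. Then $|T_tu|\leq1$. Put $f:=P(D)u$.

\medskip
{\it Step 1. Admissible sequences.} Choose a closed ball $B\subseteq Y$ and $\varphi\in C_c^\infty$ with support in the interior of $B$ such that $\varphi u$ is not smooth. There are $k_0$ and $\theta_j\in\R^d$ with $R_j:=|\theta_j|\to\infty$ and
\begin{equation}\label{rough}
|\widehat{\varphi u}(\theta_j)|\geq R_j^{-k_0}.
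\end{equation}
Choose $g_1,g_2,\ldots\in C_c^\infty(\R^d)$ such that, for $v\in\{u,f\}$, near each point outside $\ssupp v$ the function $v$ agrees with some $g_l$. Each $\hat g_l$ decreases rapidly. By a diagonal argument there are numbers $L_j\leq(\log R_j)^2$ with $L_j/\log R_j\to\infty$ such that, for every $l$ and all large $j$,
\[\sup_{|\xi|\geq R_j/4}|\hat g_l(\xi)|\leq e^{-L_j}.\]

We call a sequence $\mathcal A=(\xi_j,t_j)$, indexed by an infinite subset of $\N$, {\it admissible} if $|\xi_j|/R_j\to1$, $t_j\to\infty$ and $t_j\leq L_j$. Moving $\xi_j$ by $O(t_j)$ preserves admissibility. We call $v$ {\it negligible at $x$ along $\mathcal A$} if there is $c>0$ such that, for all large $j$,
\[|T_{t_j}v(y,\xi_j+t_j\eta)|\leq e^{-ct_j}\qquad(|y-x|\leq c,\ |\eta|\leq c).\]
Let $S(\mathcal A)$ be the set of points at which $u$ is not negligible along $\mathcal A$. It is closed, and $x\in S(\mathcal A)$ if and only if, along a subsequence, there are $x_j\to x$ and $\eta_j\to0$ with
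\begin{equation}\label{carried}
t_j^{-1}\log|T_{t_j}u(x_j,\xi_j+t_j\eta_j)|\to0.
\end{equation}

If $v\in\{u,f\}$ and $x\notin\ssupp v$, then $v$ is negligible at $x$ along every admissible sequence. Indeed, let $v=g_l$ in the ball of radius $2\delta$ about $x$. For $|y-x|\leq\delta$ we have $|T_{t_j}(v-g_l)(y,\cdot)|\leq Ce^{-\delta^2t_j/2}$. For $|\xi|\geq R_j/2$ and large $j$, \eqref{up} with $s=0$ and \eqref{tail} give
\[|T_{t_j}g_l(y,\xi)|\leq e^{-L_j}+Ce^{-R_j^2/(64t_j)}\leq C'e^{-t_j}.\]
In particular, $S(\mathcal A)\subseteq\ssupp u$.

Let $\mathcal Q$ be the set of all polynomials $Q$ for which there is an admissible $\mathcal A=(\xi_j,t_j)$ with $P_{\xi_j,t_j}\to Q$ and $S(\mathcal A)\cap Y\neq\emptyset$.

\medskip
{\it Step 2. $\mathcal Q$ is not empty.} Let $M_j$ be the maximum of $|T_{L_j}u(x,\xi)|$ over $x\in B$, $|\xi-\theta_j|\leq R_j^{1/2}$. Suppose that $M_j\leq e^{-cL_j}$ for some $c>0$ and all large $j$. Put $\psi_j:=1_B*\gamma_{1/L_j}$. Then
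\[\widehat{\psi_ju}(\xi)=(L_j/2\pi)^{d/2}\int_BT_{L_j}u(x,\xi)\,dx\]
is $O(R_j^{-k})$ for every $k$ when $|\xi-\theta_j|\leq R_j^{1/2}$, and $|\widehat{\psi_ju}|\leq1$ everywhere. Convolving with the rapidly decreasing function $\hat\varphi$, we see that $\widehat{\varphi\psi_ju}(\theta_j)=O(R_j^{-k})$ for every $k$. By \eqref{tail}, also $\sup|\varphi(1-\psi_j)|=O(R_j^{-k})$ for every $k$. This contradicts \eqref{rough}.

Hence $L_j^{-1}\log M_j\to0$ along a subsequence. Let $(x_j,\xi_j)$ be maximum points, and pass to a further subsequence along which $x_j$ and $P_{\xi_j,L_j}$ converge. By \eqref{carried}, the limit of the polynomials belongs to $\mathcal Q$.

\medskip
{\it Step 3. No element of $\mathcal Q$ is constant.} Let $\mathcal A$ be admissible, let $P_{\xi_j,t_j}$ converge to a constant, necessarily of modulus one, and let $x\in Y$. We show that $x\notin S(\mathcal A)$. The functions $F_j:=F_{\xi_j,t_j}u$ and $G_j:=F_{\xi_j,t_j}f$ satisfy $P(\xi_j+D)F_j=G_j$, that is,
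\[P_{\xi_j,t_j}(D/t_j)F_j=G_j/\tilde P(\xi_j,t_j).\]
Here $\tilde P(\xi_j,t_j)$ is bounded away from zero, since some derivative of $P$ is a non-zero constant. Let $m_j(\rho)$ be the maximum of $|F_j|$ on the closed polydisc of radius $\rho$ about $x$. As $f$ is negligible at $x$, \eqref{entire} provides $c,r>0$ such that, for large $j$, we have $|G_j|\leq e^{-ct_j}$ on the polydisc of radius $2r$ and $m_j(2r)\leq e^{ct_j}$. Cauchy's inequalities on polydiscs of radius $1/t_j$ now give
\[m_j(\rho)\leq Ce^{-ct_j}+\alpha_j\,m_j(\rho+1/t_j)\qquad(\rho\leq2r),\]
with $\alpha_j\to0$ independent of $\rho$. Iterating $\lfloor rt_j\rfloor$ times, we get for large $j$
\[m_j(r)\leq2Ce^{-ct_j}+\alpha_j^{\lfloor rt_j\rfloor}e^{ct_j}\leq e^{-ct_j/2}.\]
By \eqref{entire}, $u$ is negligible at $x$.

\medskip
{\it Step 4. Passing to a smaller scale.} For a polynomial $Q\neq0$ let $Q^\flat$ be its non-zero homogeneous part of lowest degree, normalized to have norm one. Let $\mathcal A$ be admissible, $P_{\xi_j,t_j}\to Q$ and $x\in S(\mathcal A)$. We claim that, along a subsequence, there are $x_j\to x$ and an admissible sequence $(\xi_j',s_j)$ with
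\begin{gather}
t_j^{3/4}\leq s_j=o(t_j),\qquad\xi_j'-\xi_j=o(t_j),\label{scale}\\
s_j^{-1}\log|T_{s_j}u(x_j,\xi_j')|\to0,\qquad P_{\xi_j',s_j}\to Q^\flat.\label{zoom}
\end{gather}
In particular, $Q\in\mathcal Q$ implies $Q^\flat\in\mathcal Q$.

Take $x_j,\eta_j$ as in \eqref{carried}. Choose $\delta_j\to0$ so slowly that $\delta_j$ is at least as large as $|\eta_j|$, $t_j^{-1/4}$ and $\|P_{\xi_j,t_j}-Q\|$, and that
\[|T_{t_j}u(x_j,\xi_j+t_j\eta_j)|\geq e^{-\delta_j^2t_j}.\]
Put $\varepsilon_j:=\delta_j^{1/(m+1)}$ and $s_j:=\varepsilon_jt_j$. By \eqref{tail} with $\kappa=1/2$, the set $\{|\theta|\geq3\delta_jt_j\}$ has $\gamma_{t_j-s_j}$-measure at most $\frac12e^{-\delta_j^2t_j}$ for large $j$. So \eqref{up} yields $\xi_j'$ with
\[|\xi_j'-\xi_j|\leq4\delta_jt_j,\qquad|T_{s_j}u(x_j,\xi_j')|\geq\tfrac12e^{-\delta_j^2t_j}.\]
This gives \eqref{scale} and the first part of \eqref{zoom}. Moreover, $\xi_j'=\xi_j+s_j\omega_j$ with $\omega_j\to0$. Thus $P(\xi_j'+s_j\eta)$ is a positive multiple of
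\[P_{\xi_j,t_j}(\varepsilon_j(\omega_j+\eta))=Q(\varepsilon_j(\omega_j+\eta))+O(\varepsilon_j^{m+1})\qquad(|\eta|\leq1).\]
Dividing by $\varepsilon_j^{\deg Q^\flat}$, where $\deg Q^\flat\leq m$, we obtain the second part.

\medskip
{\it Step 5. Exterior normals.} A unit vector $N$ is an {\it exterior normal} of a closed set at one of its points $x$ if, for some $r>0$, the set misses the open ball of radius $r$ about $x+rN$. In the situation of Step 4, let $x\in Y$ and let $N$ be an exterior normal of $S(\mathcal A)$ at $x$, with radius $r$. We claim that
\begin{equation}\label{normal}
[Q^\flat(N+\cdot)]\in\mathcal Q.
\end{equation}
This polynomial is the limit belonging to the admissible sequence $\mathcal A':=(\xi_j'+s_jN,s_j)$. So it suffices to prove $x\in S(\mathcal A')$.

Consider the subharmonic functions on $\C$
\[h_j(\zeta):=s_j^{-1}\log|F_{\xi_j',s_j}u(x_j+\zeta N)|+\re(\zeta^2)/2.\]
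By \eqref{entire}, for real $a,b$,
\begin{equation}\label{hj}
h_j(a-ib)=s_j^{-1}\log|T_{s_j}u(x_j+aN,\xi_j'+s_jbN)|+a^2/2.
\end{equation}
Hence $h_j(a-ib)\leq a^2/2$ and $h_j(0)\to0$.

Fix $b$ and $0<\rho<a<r$. The closed ball of radius $(\rho+a)/2$ about $x+aN$ misses $S(\mathcal A)$, and $\xi_j'+s_jbN=\xi_j+o(t_j)$. By compactness there is $c>0$ such that, for large $j$,
\[|T_{t_j}u(x_j+aN+y,\xi_j'+s_jbN)|\leq e^{-ct_j}\qquad(|y|\leq\rho).\]
Therefore \eqref{down} and \eqref{tail} give, for $0<\kappa<1$,
\[|T_{s_j}u(x_j+aN,\xi_j'+s_jbN)|\leq(t_j/s_j)^{d/2}\big(e^{-ct_j}+C_\kappa e^{-\kappa\rho^2s_j/2}\big).\]
By \eqref{scale} it follows that $\limsup h_j(a-ib)\leq(a^2-\kappa\rho^2)/2$. Letting $\kappa\to1$ and $\rho\to a$, we find $\limsup h_j\leq0$ in the strip $0<\re\zeta<r$.

By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{H}, a subsequence of $(h_j)$ converges in $L^1_{\rm loc}$ to a subharmonic function $h$, and along it $\limsup h_j\leq h$ everywhere, with equality almost everywhere. In particular $h(0)\geq0$. The two upper bounds for $h$ required in Lemma \ref{hopf} hold almost everywhere, hence everywhere by the mean value inequality. So $h=0$ in the strip. If $x$ were not in $S(\mathcal A')$, then by \eqref{hj} the $h_j$ would eventually be bounded above by a negative constant in a fixed neighbourhood of $-i$. This neighbourhood meets the strip, a contradiction. This proves \eqref{normal}.

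\medskip
{\it Step 6. Conclusion.} Put $\Lambda(Q):=\{w\in\R^d;\,\partial_wQ=0\}$ and choose $Q\in\mathcal Q$ with $\dim\Lambda(Q)$ maximal. Since $\Lambda(Q)\subseteq\Lambda(Q^\flat)$, Step 4 allows us to assume that $Q$ is homogeneous. Its degree $k$ is positive by Step 3, so $Q$ vanishes on $V:=\Lambda(Q)$. Let $\mathcal A$ be an admissible sequence with limit $Q$ such that $S:=S(\mathcal A)$ meets $Y$. Lemma \ref{sigma} iv) shows that $\sigma_P(V)=0$.

Let $N$ be an exterior normal of $S$ at a point of $Y$ and put $Q_1:=Q(N+\cdot)$. By Steps 5 and 4, $Q_1^\flat\in\mathcal Q$. Clearly $V\subseteq\Lambda(Q_1^\flat)$. Euler's identity reads
\[\partial_NQ_1(\eta)=kQ_1(\eta)-\langle\eta,\nabla Q_1(\eta)\rangle.\]
The right hand side has no term of degree less than $\deg Q_1^\flat$, so $\partial_NQ_1^\flat=0$. The maximality of $\dim V$ now forces $N\in V$.

Finally, let $x\in S\cap Y$, and let $w\in V^\perp$ be so small that $Y$ contains the closed ball of radius $2|w|$ about $x$. Put $g(\tau):=\dist(x+\tau w,S)^2$ for $0\leq\tau\leq1$. A point $y\in S$ nearest to $x+\tau w$ lies in $Y$. The vector $x+\tau w-y$ is zero or a multiple of an exterior normal at $y$, so it is orthogonal to $w$. Consequently
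\[g(\tau')\leq|x+\tau'w-y|^2=g(\tau)+(\tau'-\tau)^2|w|^2\qquad(0\leq\tau,\tau'\leq1).\]
Thus $g$ is constant and $x+w\in S$. So the points of $S$ form an open and closed subset of $Y\cap(x+V^\perp)$. Since $S\subseteq\ssupp u$, the theorem follows.
\end{proof}

\begin{theo}\label{convex}
An open set $X\subseteq\R^d$ is $P$-convex for singular supports if and only if $d_X$ satisfies the minimum principle along $V^\perp$ for every subspace $V$ with $\sigma_P(V)=0$.
\end{theo}

\begin{proof}
Necessity is (H4). For sufficiency we may assume $X\neq\R^d$, by (H2). Let $K\subseteq X$ be compact and non-empty, $\delta:=\min_Kd_X$ and $Y:=\{x\in\R^d;\,d_X(x)<\delta\}$. Let $u\in\mathscr{E}'(X)$ with $\ssupp P(-D)u\subseteq K$.

If $u$ is not smooth in $Y$, Theorem \ref{propagation} for $P(-D)$ yields a component $Z\subseteq\ssupp u$ of some $Y\cap(x+V^\perp)$ with $\sigma_P(V)=0$. Then $\overline Z$ is a compact subset of $X$, and its boundary in $x+V^\perp$ misses $Y$. So $d_X\geq\delta$ on this boundary while $d_X<\delta$ on $Z$, against the minimum principle. Hence $u$ is smooth in $Y$. By (H2), $\ssupp u$ lies in the compact subset $\ch K\cap\{d_X\geq\delta\}$ of $X$.
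\end{proof}

\section{The augmented operator}

For the definitions of $(\Omega)$ and $(P\Omega)$ we refer to \cite{DK1}. They enter only through the results quoted in the following proof.

\begin{theo}\label{main}
For every non-constant polynomial $P$ and every open $X\subseteq\R^d$ the following are equivalent.
\begin{itemize}
\item[i)] $P^+(D)$ is surjective on $\mathscr{D}'(X\times\R)$.
\item[ii)] $P(D)$ is surjective on $\mathscr{D}'(X)$ and its kernel there has $(P\Omega)$.
\item[iii)] $P(D)$ is surjective on $C^\infty(X)$ and its kernel there has $(\Omega)$.
\item[iv)] $X\times\R$ is $P^+$-convex for singular supports.
\item[v)] $d_X$ satisfies the minimum principle along $V^\perp$ for every subspace $V\subseteq\R^d$ with $\sigma_P^0(V)=0$.
\end{itemize}
\end{theo}

\begin{proof}
iv)$\Leftrightarrow$v). Let $\pi:\R^{d+1}\to\R^d$ be the projection. By \cite[Lemma 1]{FK}, a subspace $U\subseteq\R^{d+1}$ has $\sigma_{P^+}(U)=0$ if and only if $\sigma_P^0(\pi U)=0$. Also $d_{X\times\R}=d_X\circ\pi$. So (H4) with $U=V\times\R$ shows that iv) implies v). Conversely, $U^\perp\supseteq(\pi U)^\perp\times\{0\}$ for every $U$. Hence v) implies iv) by Lemma \ref{minimum} and Theorem \ref{convex}.

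iv)$\Rightarrow$i). For $u\in\mathscr{E}'(X)$ we have $\ssupp(u\otimes\delta_0)=\supp u\times\{0\}$. So iv) implies that $X$ is $P$-convex for supports. This makes $X\times\R$ $P^+$-convex for supports \cite[Proposition 1]{FK}, and (H1) applies.

i)$\Rightarrow$ii). Given $f\in\mathscr{D}'(X)$, solve $P^+(D)v=f\otimes1$ and test $v$ in the last variable against a function with integral one. This gives a solution of $P(D)u=f$. For surjective $P(D)$, the equivalence of i) and $(P\Omega)$ is \cite[Proposition 8.3]{BD}.

ii)$\Rightarrow$iii). By (H1), $P(D)$ is surjective on $C^\infty(X)$. In that case $(P\Omega)$ for the distributional kernel implies $(\Omega)$ for the smooth one \cite[Theorem 1.2]{DK1}.

iii)$\Rightarrow$iv). By \cite[Theorem 1.1(a)]{DK2}, iii) has the following consequence. For each open $X_1\Subset X$ there is an open $X_2\Subset X$ such that, for every open $X_3\Subset X$ and $x_0\in X_3\setminus\overline{X_2}$, there are $k,s,C>0$ and distributions $E_\varepsilon$, $0<\varepsilon<1$, with $P(D)E_\varepsilon=\delta_{x_0}$ in $X_3$ and
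\[|E_\varepsilon(\varphi)|\leq\varepsilon\|\varphi\|_{C^k}\ \ (\varphi\in C_c^\infty(X_1)),\qquad|E_\varepsilon(\varphi)|\leq C\varepsilon^{-s}\|\varphi\|_{C^k}\ \ (\varphi\in C_c^\infty(X_3)).\]

Let $K\subseteq X\times\R$ be compact and choose $X_1\supseteq\pi K$. Let $u\in\mathscr{E}'(X\times\R)$ with $\ssupp P^+(-D)u\subseteq K$, and let $x_0\in X\setminus\overline{X_2}$. Choose $X_3$ containing $X_1$, $x_0$ and $\pi(\supp u)$. Write $P^+(-D)u=f+g$ with $f\in\mathscr{E}'(X_1\times\R)$ and $g\in C_c^\infty(X_3\times\R)$.

Fix $\chi\in C_c^\infty(\R^d)$ with small support and $\chi(0)=1$. For $v\in\mathscr{E}'(\R^{d+1})$ let $v_\theta(x)$ be the Fourier transform of $(y,t)\mapsto\chi(y)v(x+y,t)$ at $\theta\in\R^{d+1}$. Then $f_\theta\in C_c^\infty(X_1)$, $u_\theta,g_\theta\in C_c^\infty(X_3)$ and $P(-D)u_\theta=f_\theta+g_\theta$. As $\theta\to\infty$, $\|f_\theta\|_{C^k}$ grows at most polynomially and $\|g_\theta\|_{C^k}$ decreases rapidly. Hence there is $a$ such that for every $b$ and $|\theta|>1$
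\[|u_\theta(x_0)|=|E_\varepsilon(f_\theta+g_\theta)|\leq C'\varepsilon|\theta|^a+C_b\,\varepsilon^{-s}|\theta|^{-b}.\]
Taking $\varepsilon=|\theta|^{-l}$ with arbitrary $l$, we see that $u_\theta(x_0)$ decreases rapidly. So $u$ is smooth near $\{x_0\}\times\R$. By (H2), $\ssupp u\subseteq\ch K\cap(\overline{X_2}\times\R)$, which is compact in $X\times\R$.
\end{proof}

We call a subspace $V\neq\{0\}$ {\it exceptional} for $P$ if $\sigma_P^0(V)=0<\sigma_P(V)$. Theorem \ref{main}, (H1), (H3), (H4) and Lemma \ref{minimum} give the following.

\begin{cor}\label{criterion}
Let $P(D)$ be surjective on $\mathscr{D}'(X)$. Then $P^+(D)$ is surjective on $\mathscr{D}'(X\times\R)$ if and only if $d_X$ satisfies the minimum principle along $V^\perp$ for every exceptional $V$. In particular, $P$ admits no counterexample if every exceptional subspace is a characteristic line.
\end{cor}

If $V$ is exceptional, then by Lemma \ref{sigma} iii) there are $\xi_j$, $t_j$ and $Q$ with
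\begin{equation}\label{exceptional}
t_j\to\infty,\qquad P_{\xi_j,t_j}\to Q,\qquad Q|_V=0.
\end{equation}
Since $Q(0)=0$, the value $P(\xi_j)$ is $o(\|P(\xi_j+t_j\,\cdot)-P(\xi_j)\|)$, and $Q$ is also the limit of $[P(\xi_j+t_j\,\cdot)-P(\xi_j)]$.

\begin{prop}\label{weaker}
If $\tilde P(\xi,1)\leq C\tilde P_m(\xi,1)$ for all $\xi\in\R^d$, then $P$ admits no counterexample. This applies if $P$ is homogeneous, of principal type, or hyperbolic.
\end{prop}

\begin{proof}
For $\lambda\geq1$ we have $|P(\lambda\xi)|\leq C\tilde P_m(\lambda\xi,\lambda)=C\lambda^m\tilde P_m(\xi,1)$. Using $\lambda=1,\ldots,m+1$ to separate the homogeneous parts, we get $\tilde P_k(\xi,1)\leq C'\tilde P_m(\xi,1)$ for all $k$. By homogeneity, $\tilde P_k(\xi,t)\leq C't^{k-m}\tilde P_m(\xi,t)$. Hence
\[\|P_{\xi,t}-(P_m)_{\xi,t}\|\leq C''/t\qquad(\xi\in\R^d,\ t\geq1).\]
If $V$ were exceptional, \eqref{exceptional} would give $\|(P_m)_{\xi_j/t_j,1}\|_V\to0$. Lemma \ref{sigma} iii) for $P_m$ would then imply $\liminf_{\xi\to\infty}\|P_{\xi,t}\|_V\leq C''/t$ for all $t>1$, that is, $\sigma_P(V)=0$. So there is no exceptional subspace.

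For principal type, $\nabla P_m$ has no real zero except possibly $0$, and the hypothesis follows from $\tilde P_m(\xi,1)\geq c(1+|\xi|)^{m-1}$. For hyperbolic $P$ it is Svensson's theorem \cite[Theorem 12.4.6]{H}.
\end{proof}

\begin{prop}\label{two}
No polynomial of degree at most two admits a counterexample.
\end{prop}

\begin{proof}
Degree one is covered by Proposition \ref{weaker}. Let $m=2$ and let $V$ be exceptional. We show that $V$ is a characteristic line. Write $P_2(\xi)=B(\xi,\xi)$ with $B$ symmetric and bilinear. Put $\Lambda:=\{\xi\in\R^d;\,B(\xi,\cdot)=0\}$ and $E:=P_1(\Lambda)$, a real subspace of $\C$. We claim that
\begin{equation}\label{none}
\text{no }\omega\in\R^d\setminus\Lambda\text{ satisfies both }P_2(\omega)\in E\text{ and }B(\omega,\cdot)|_V=0.
\end{equation}
Otherwise choose $\beta\in\Lambda$ with $P_1(\beta)=-P_2(\omega)$. Then
\[P(s\omega+s^2\beta+\eta)=s\big(2B(\omega,\eta)+P_1(\omega)\big)+P(\eta).\]
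So $2B(\omega,\cdot)+P_1(\omega)$ is a localization at infinity, and Lemma \ref{sigma} ii) gives the contradiction $\sigma_P(V)=0$.

Take $\xi_j,t_j,Q$ as in \eqref{exceptional} and let $\xi_j'$ be the component of $\xi_j$ orthogonal to $\Lambda$. Then
\[P(\xi_j+t_j\eta)-P(\xi_j)=2t_jB(\xi_j',\eta)+t_jP_1(\eta)+t_j^2P_2(\eta).\]
Suppose that $|\xi_j'|/t_j\to\infty$ and $\xi_j'/|\xi_j'|\to\omega$ along a subsequence. Then $Q=[B(\omega,\cdot)]$ and $P(\xi_j)=o(|\xi_j'|^2)$. As $P(\xi_j)-P(\xi_j')\in E$, division by $|\xi_j'|^2$ gives $P_2(\omega)\in E$, against \eqref{none}. Thus $\xi_j'/t_j$ is bounded, and the principal part of $Q$ is a multiple of $P_2$. Hence $P_2$ vanishes on $V$, and $B$ vanishes on $V\times V$.

Now \eqref{none} with $\omega\in V$ shows that $V\subseteq\Lambda$. Applied to an arbitrary $\omega\notin\Lambda$, it then shows that $E\neq\C$. If $\dim V\geq2$, there is therefore $\beta\in V\setminus\{0\}$ with $P_1(\beta)=0$. Then $P$ is invariant under translation by $\R\beta$, so it is one of its own localizations at infinity. Again Lemma \ref{sigma} ii) gives $\sigma_P(V)=0$. So $\dim V=1$.
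\end{proof}

\begin{prop}\label{three}
For $d\geq3$, no hypoelliptic polynomial of degree three admits a counterexample.
\end{prop}

\begin{proof}
Let $Z$ be the real zero set of $P_3$. For $\omega\in Z$ we have $s^{-2}P(s\omega+\eta)\to\langle\nabla P_3(\omega),\eta\rangle+P_2(\omega)$ as $s\to\infty$. Since localizations at infinity are constant, $\nabla P_3=0$ on $Z$. For $\omega,\omega'\in Z$, all four coefficients of the binary cubic $P_3(a\omega+b\omega')$ therefore vanish. So $Z$ is a subspace.

Choose orthogonal coordinates $\xi=(\tau,\xi')$ with $e_1\perp Z$, and normalize $P_3(e_1)=1$. As $\xi'\to\infty$, the imaginary parts of the three roots of $P(\cdot,\xi')$ tend to infinity in modulus. Because $d-1\geq2$, the number $n$ of roots in the upper half plane is the same for all large $\xi'$. We compare the roots for $\xi'=s\omega$ as $s\to+\infty$ and as $s\to-\infty$, where $\omega\in\R^{d-1}\setminus\{0\}$.

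If $(0,\omega)\notin Z$, the roots are $s\tau_k+o(|s|)$ with non-real $\tau_k$. This gives $n=3-n$, which is impossible. Hence $Z=\{\tau=0\}$ and $P_3=\tau^2(\tau+\ell(\xi'))$ with a complex linear form $\ell$. If $\ell(\omega)\neq0$, then $\ell(\omega)$ is not real. One root is $-s\ell(\omega)+O(1)$, and so is the sum of all three. The other two roots thus have a bounded sum and lie in opposite half planes. Then $n$ would depend on the sign of $s$. Therefore $P_3=\tau^3$.

Next suppose that $P_2(0,\omega)=0$. Then $P(\tau,s\omega)=P(\tau,0)+s(a\tau+b)$. If $a\neq0$ or $a=b=0$, one root stays bounded. Otherwise the roots are the cube roots of $-bs$ up to $O(1)$, and again $n=3-n$. Both cases are impossible, so $|P_2(0,\xi')|\geq c|\xi'|^2$ with $c>0$.

Let $V$ be exceptional and take $\xi_j=(\tau_j,\xi_j')$, $t_j$, $Q$ as in \eqref{exceptional}. For $|\eta|\leq1$,
\[P(\xi_j+t_j\eta)-P(\xi_j)=\big((\tau_j+t_j\eta_1)^3-\tau_j^3\big)+O\big(t_j(|\xi_j|+t_j)\big),\]
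and the norm of the first term is comparable to $t_j(\tau_j^2+t_j^2)$. If $\tau_j^2+t_j^2=O(|\xi_j|)$, the right hand side is $O(|\xi_j|^{3/2})$, whereas $|P(\xi_j)|\geq c|\xi_j|^2/2$ for large $j$. This contradicts $Q(0)=0$. So the first term dominates along a subsequence, and $Q$ depends only on $\eta_1$. Consequently $e_1\in V^\perp$.

By Corollary \ref{criterion} and Lemma \ref{minimum} it remains to see that $P$-convexity for supports implies the minimum principle along $\R e_1$. If this principle fails, there is a segment $[y,z]\subseteq X$ parallel to $e_1$ containing a point $x$ with $d_X(x)<\min\{d_X(y),d_X(z)\}$. Since $P_3=\tau^3$, for every $\varepsilon>0$ there is a non-zero smooth solution of $P(-D)v=0$ with support within distance $\varepsilon$ of $\R e_1$; see \cite{Cohoon} or \cite[Section 2]{CK}. Translate it so that $x\in\supp v$, and cut it off in the first variable just beyond $y$ and $z$. For small $\varepsilon$ we obtain $u\in C_c^\infty(X)$ with $x\in\supp u$ and with $\supp P(-D)u$ as close to $\{y,z\}$ as we please. This violates (H3).
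\end{proof}

\section{The examples}

The set $X$ in \cite{K3} is the complement of a cone. The next construction uses a curved boundary and works for every exceptional subspace that is not characteristic.

\begin{theo}\label{domain}
If $P$ has an exceptional subspace $V$ which is not characteristic, then there is a bounded open set $X$ such that $(P,X)$ is a counterexample.
\end{theo}

\begin{proof}
Choose a unit vector $N\in V$ with $P_m(N)\neq0$. Put $W:=V^\perp\neq\{0\}$ and write $x=x_V+x_W$ accordingly. By Lemma \ref{sigma} i), the subspaces $U$ with $\sigma_P(U)=0$ form a compact family, and none of them contains $V$. So there is $c>0$ such that each $U^\perp$ contains a unit vector $w$ with $|w_V|\geq c$. Fix $C>c^{-2}$ and put
\[\phi(x):=\langle x,N\rangle+C|x_V|^2-|x_W|^2,\qquad X:=\{x;\,|x|<r,\ \phi(x)<0\}.\]
Here $r>0$ is so small that $P_m(\nabla\phi(x))\neq0$ for $|x|\leq r$.

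For $w$ as above, $\phi$ is convex on all lines parallel to $w$. So these lines meet $X$ in convex sets. By Lemma \ref{minimum} and Theorem \ref{convex}, $X$ is $P$-convex for singular supports.

Let $K\subseteq X$ be compact and $u\in\mathscr{E}'(X)\setminus\{0\}$ with $\supp P(-D)u\subseteq K$. The level surfaces of $\phi$ are non-characteristic in $X$. By Holmgren's theorem \cite[Theorem 8.6.5]{H}, a maximum point of $\phi$ on $\supp u$ therefore belongs to $K$. With (H2) we obtain $\supp u\subseteq\ch K\cap\{\phi\leq\max_K\phi\}$, a compact subset of $X$. Thus $P(D)$ is surjective on $\mathscr{D}'(X)$, by (H1).

For small $\delta>0$ the disc $\{-\delta N+y;\,y\in W,|y|\leq r/2\}$ lies in $X$. At its centre $d_X\leq\delta$, since $0\notin X$. As $\delta\to0$, its boundary tends to a compact subset of $X$. So the minimum principle along $W$ fails, and $P^+(D)$ is not surjective by Theorem \ref{main}.
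\end{proof}

Together with Corollary \ref{criterion} this gives the following.

\begin{cor}\label{classification}
Suppose that $P$ has no characteristic subspace of dimension two. Then $P$ admits a counterexample if and only if it has an exceptional subspace which is not characteristic.
\end{cor}

Theorem \ref{main} covers every pair $(P,X)$, but we do not classify the polynomials admitting a counterexample without the hypothesis of Corollary \ref{classification}. The remaining case is that all exceptional subspaces are characteristic and one of them has dimension at least two. There one has to know which minimum principles follow from $P$-convexity for supports, as in Proposition \ref{three}. The possible orders and dimensions can nevertheless be determined completely.

\begin{theo}\label{range}
A counterexample of order $m$ in $\R^d$ exists if and only if $d\geq3$ and $m\geq3$. A hypoelliptic one exists if and only if $d\geq3$ and $m\geq4$. In all these cases $X$ can be chosen bounded.
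\end{theo}

\begin{proof}
For $d=1$ there is no exceptional subspace, and for $d=2$ there is no counterexample by \cite{K2}. Together with Propositions \ref{two} and \ref{three}, this proves necessity. Let $d\geq3$. By Theorem \ref{domain} and Lemma \ref{sigma} i) it suffices to find $P$ and a subspace $V$ with $\sigma_{P_m}^0(V)=0<\sigma_P(V)$ and $P_m|_V\neq0$.

\medskip
{\it Order three.} With $\xi'=(\xi_3,\ldots,\xi_d)$ let
\[P(\xi):=\xi_1|\xi'|^2+i(\xi_1^2+\xi_2^3),\qquad V:=\R^2\times\{0\}.\]
Then $P_3(e_2)=i$. Since $s^{-1}P_3(se_1+\eta)\to|\eta'|^2$ as $s\to\infty$, we have $\sigma_{P_3}^0(V)=0$. The number $M:=\tilde P(\xi,1)$ bounds $P$ and all its derivatives at $\xi$ up to a constant factor. Looking at $P$, $\partial_1P$ and $\partial_2P$, we see that
\[|\xi_1||\xi'|^2,\quad|\xi_1^2+\xi_2^3|,\quad|\xi'|^2,\quad|\xi_1|,\quad\xi_2^2\]
are all $O(M)$. Thus $M\to\infty$ as $\xi\to\infty$, and $\xi_1^2=O(M^{3/2})$. It follows that
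\[|\nabla_{\xi'}P(\xi)|=2|\xi_1|^{1/2}\big(|\xi_1||\xi'|^2\big)^{1/2}=O(M^{7/8}).\]
Hence every localization at infinity is independent of $\eta'$, and $\sigma_P(V)=1$.

\medskip
For $m\geq4$ we let $P=(1+|\xi|^2)^kp$ with $k\geq0$ and $p$ of degree four or five. In both cases we check that $|p|\to\infty$ and $\nabla p/p\to0$ at infinity. Then all localizations at infinity of $p$ and $P$ are constant, so $P$ is hypoelliptic and $\sigma_P\equiv1$. As in \cite{K3} and \cite[Example 6.4]{H72}, $P_m$ will have a factor $q$ with a simple real zero $\omega$. Every limit point of $(P_m)_{s\omega,2}$ as $s\to\infty$ is then divisible by $\langle\nabla q(\omega),\cdot\rangle$. So $\sigma_{P_m}^0(V)=0$ whenever this linear form vanishes on $V$. In the estimates below $r:=|\xi|\geq1$.

\medskip
{\it Even order.} Let
\[q:=\xi_1^2-\xi_2^2-\ldots-\xi_d^2,\qquad p:=q^2+i\xi_1^3.\]
Since $q=2\xi_1^2-r^2$, either $|\xi_1|\geq r/2$ or $|q|\geq r^2/2$. Hence $|p|\geq c(q^2+r^3)$, and $|\nabla p|=O(|q|r+r^2)=O(|p|^{5/6})$. Take $\omega=e_1+e_2$ and $V=\R e_3$; here $P_m(e_3)=1$.

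\medskip
{\it Odd order.} Let
\[q:=\xi_2\xi_3+i(\xi_1^2+\xi_2^2),\qquad p:=\xi_1^3q+|\xi|^4.\]
Put $a:=|\xi_1|$ and $\rho:=\max\{|\xi_1|,|\xi_2|\}$. Then $|\im p|\geq a^3\rho^2$. If $a^3\rho\leq r^3/2$, then $\re p\geq r^4/2$. Otherwise $\rho^4\geq r^3/2$, so that $a^3\rho^2\geq cr^{15/4}$. In both cases $|p|\geq c'r^{15/4}$. Consequently
\[|\nabla p|=O(a^2\rho r+r^3)=O\big(|p|^{1/2}r^{3/2}+r^3\big)=O(|p|^{9/10}).\]
Take $\omega=e_3$, where $\nabla q(\omega)=e_2$, and $V=\R e_1$; here $P_m(e_1)=i$.
\end{proof}

By Theorem \ref{main}, in each of these examples the kernel of the surjective operator $P(D):C^\infty(X)\to C^\infty(X)$ fails $(\Omega)$.

\end{document}
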